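\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Alg}{\mathbb{O}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Contractible manifolds with non-Euclidean compact subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57N35, 57Q35; Secondary 57R65, 20J05}
\keywords{Contractible open manifold, embedding, ends, semistable, plus construction, homology localization}

\begin{abstract}
For each $n\geq5$ we construct a contractible open $n$--manifold containing a compact set that cannot be topologically embedded in $\R^n$, or in any rational homology $n$--sphere. By work of McMillan and the Poincar\'e conjecture, this is impossible in dimension three. We also show that, for $n\geq5$, it is impossible when the fundamental group at infinity is semistable.
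\end{abstract}

\maketitle

\section{Introduction}

Contractible open $3$--manifolds occur in great variety, but their compact subsets are all familiar objects. The following statement combines work of McMillan from 1961 with Perelman's proof of the Poincar\'e conjecture.

\begin{theorem}[From \cite{Mc} and \cite{MT}]\label{mcmillan}
Every contractible open $3$--manifold is an increasing union of handlebodies. In particular, each of its compact subsets embeds in $\R^3$.
\end{theorem}

The manifold as a whole need not embed. Kister and McMillan \cite{KM} showed that an example proposed by Bing does not embed in $\R^3$, and Haken \cite{Ha} showed that it embeds in no compact $3$--manifold. Sternfeld \cite{Ste} and Gu \cite{Gu} produced contractible open $n$--manifolds that embed in no compact $n$--manifold, for every $n\geq3$. These arguments rest on a quantity, such as the rank of a fundamental group, that grows without bound along an exhaustion. They do not obstruct the embedding of any one compact set.

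This leaves the question of whether the second assertion of Theorem \ref{mcmillan} holds in higher dimensions: \emph{does every compact subset of a contractible open $n$--manifold $M^n$ embed in $\R^n$?} For $n\geq5$ there is a good deal of evidence in favor. By Stallings \cite{St1}, the product $M^n\times\R$ is homeomorphic to $\R^{n+1}$, and every compact subpolyhedron of $M^n$ of codimension at least three lies in a ball. The answer is also yes for interiors of compact contractible manifolds and for the exotic universal covers of Davis \cite{Da}. We know of no earlier counterexample in any dimension. Our principal result is that the answer is no.

\begin{maintheorem}
For each $n\geq5$ there are a contractible open PL $n$--manifold $M^n$ and a compact codimension $0$ submanifold $C\subset M^n$ that admits no topological embedding in any closed $n$--manifold with the rational homology of $S^n$. In particular, $C$ does not embed in $\R^n$.
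\end{maintheorem}

Although $C$ is compact, its presence forces bad behavior at infinity.

\begin{theorem}\label{positive}
If a contractible open PL $n$--manifold ($n\geq5$) is semistable at infinity, then each of its compact subsets embeds in $\R^n$.
\end{theorem}

The obstruction in the Main Theorem is a loop in a finite $2$--complex $X$. The loop can be killed, without changing homology, by attaching infinitely many cells to $X$, but not by attaching finitely many. At the level of groups, this is the difference between Bousfield's $H\Z$--localization \cite{Bo} and the Vogel--Levine localization \cite{Le}. The closest earlier result is due to Mikhailov \cite{Mi}, who found a finitely presented group whose Vogel--Levine localization is not transfinitely nilpotent, and hence does not inject into its $H\Z$--localization; see also \cite{MO}. To build a manifold we need more: the infinitely many cells must be attached in a locally finite way, and the resulting end must be acyclic. We arrange this by constructing $X$ together with a self-map that is trivial on reduced homology and is adapted to the loop. No localization theory is used in the proofs.

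Sections \ref{groups} and \ref{background} contain the algebraic and topological preliminaries. In Section \ref{compact} we prove Theorem \ref{positive} and describe the obstruction. Sections \ref{outline}--\ref{manifold} prove the Main Theorem, and Section \ref{questions} lists some questions.

\section{Semigroups and group theory}\label{groups}

Commutators are written $[g,h]=ghg^{-1}h^{-1}$.

\begin{lemma}\label{assoc}
Let $g_1,g_2,g_3$ be elements of a group. Suppose $[g_1,g_3]$ is central, and $[g_2,g_3]$ commutes with both $[g_1,g_2]$ and $g_3$. Then
\[
[g_1,[g_2,g_3]]=[[g_1,g_2],g_3].
\]
\end{lemma}

\begin{proof}
Using the identity $[xy,z]=x[y,z]x^{-1}[x,z]$, we find
\[
g_1[g_2,g_3]g_1^{-1}=[\,[g_1,g_2]g_2,\,g_3]=[g_2,g_3]\,[[g_1,g_2],g_3].
\]
The two factors on the right commute. Multiply on the right by $[g_2,g_3]^{-1}$.
\end{proof}

Let $S$ be a semigroup given by a finite presentation in which both sides of every relation have length at least $2$. A \emph{word} is a nonempty string of its generators, which we call \emph{letters}. A \emph{move} replaces a subword that is one side of a relation by the other side. The move is \emph{proper} if the subword is not the whole word.

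We attach to $S$ a finitely presented group modelled on the Steinberg group. Indices range over $\{1,\dots,5\}$. Pairs $(i,j)$ and $(k,l)$ are \emph{unlinked} if $j\neq k$ and $l\neq i$. Let $F$ be the free group on symbols $x_{ij}(c)$, where $i\neq j$ and $c$ is a letter. For longer words, define elements of $F$ recursively by
\[
x_{ik}(cs)=[x_{ij}(c),x_{jk}(s)],
\]
where $j$ is the least index other than $i$ and $k$. Let $\Gamma(S)=F/R$ be defined by the following finite set of relations, in which $c$ and $c'$ are letters.
\begin{itemize}
\item[(R1)] $[x_{ij}(c),x_{kl}(c')]=1$ if $(i,j)$ and $(k,l)$ are unlinked.
\item[(R2)] $[x_{ij}(c),x_{jk}(c')]=x_{ik}(cc')$ if $i,j,k$ are distinct.
\item[(R3)] $x_{ij}(s)=x_{ij}(s')$ if $s=s'$ is a defining relation of $S$.
\end{itemize}
The next two lemmas adapt standard arguments to a setting with no identity element. Compare \cite{KrM} for finite presentability of Steinberg groups, and Section 5 of \cite{Mil} for their central extensions.

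\begin{lemma}\label{steinberg}
The following hold in $\Gamma(S)$ for all words $s$ and $s'$:
\begin{enumerate}
\item $[x_{ij}(s),x_{kl}(s')]=1$ if $(i,j)$ and $(k,l)$ are unlinked,
\item $[x_{ij}(s),x_{jk}(s')]=x_{ik}(ss')$ if $i,j,k$ are distinct, and
\item $x_{ij}(s)$ depends only on the element of $S$ represented by $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (2) holds whenever $|ss'|\leq N$. For $N=2$ this is (R2).

We first prove (1) for $|s|,|s'|\leq N$, by induction on $|s|+|s'|$. For letters it is (R1). Otherwise we may assume by symmetry that $s=s_1s_2$. Choose an index $m\notin\{i,j,k,l\}$. Then $x_{ij}(s)=[x_{im}(s_1),x_{mj}(s_2)]$, and both entries commute with $x_{kl}(s')$ by induction.

Now let $|s|=N+1$, let $s=s_1s_2s_3$, and let $i,j,k,l$ be distinct. By the previous paragraph, Lemma \ref{assoc} applies to $x_{ij}(s_1)$, $x_{jk}(s_2)$, $x_{kl}(s_3)$, and it gives
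\begin{equation}\label{cut}
[x_{ij}(s_1),x_{jl}(s_2s_3)]=[x_{ik}(s_1s_2),x_{kl}(s_3)].
\end{equation}
Fix $i$ and $l$, and consider the commutators $[x_{ij}(s'),x_{jl}(s'')]$ with $s's''=s$ and $j\neq i,l$. By \eqref{cut}, the value is unchanged when we change both the index $j$ and the place where $s$ is cut. There are three choices of $j$ and at least two places to cut, so any two choices are joined by a sequence of such changes. Thus all these commutators agree, and one of them is $x_{il}(s)$ by definition. This completes the induction for (1) and (2). Assertion (3) follows from (2) and (R3).
\end{proof}

\begin{lemma}\label{selfmap}
Let $\eta$ be a substitution that replaces each letter by a word of length at least $3$. Suppose that, for each defining relation $s=s'$ of $S$, the words $\eta(s)$ and $\eta(s')$ are related by proper moves. Let $X$ be the presentation $2$--complex of $\Gamma(S)$. Then there is a cellular map $f\colon X\to X$ that is zero on cellular chains in dimensions $1$ and $2$, and satisfies $f_*(x_{ij}(s))=x_{ij}(\eta(s))$ for all words $s$.
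\end{lemma}

\begin{proof}
Consider the central extension $F/[F,R]\to\Gamma(S)$. For $g,h\in\Gamma(S)$, let $\langle g,h\rangle$ be the commutator of lifts of $g$ and $h$. It does not depend on the lifts.

If $(i,j)$ and $(k,l)$ are unlinked and $|s|\geq2$, then $\langle x_{ij}(s),x_{kl}(s')\rangle=1$. To see this, write $x_{ij}(s)=[x_{im}(s_1),x_{mj}(s_2)]$ with $m\notin\{i,j,k,l\}$. A lift of $x_{kl}(s')$ commutes with lifts of both entries up to central elements, so it commutes with their commutator.

It follows that Lemma \ref{assoc} applies to lifts of $x_{ij}(s_1)$, $x_{jk}(s_2)$, $x_{kl}(s_3)$ when $i,j,k,l$ are distinct. So \eqref{cut} holds with $\langle\ ,\ \rangle$ in place of $[\ ,\ ]$. As before, for $|s|\geq3$ the element
\[
y_{il}(s)=\langle x_{ij}(s'),x_{jl}(s'')\rangle,\qquad s=s's'',
\]
is independent of $j$ and of the cut. It is a lift of $x_{il}(s)$. Hence the $y$'s satisfy relations (1) and (2) of Lemma \ref{steinberg}. They are also unchanged by proper moves: cut $s$ at one end of the subword being replaced, and apply Lemma \ref{steinberg}(3) to the piece that contains it.

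Define $\Theta\colon F\to[F,F]$ by $\Theta(x_{ij}(c))=x_{ij}(\eta(c))$. The image of this element in $F/[F,R]$ is $y_{ij}(\eta(c))$. By induction on length, $\Theta(x_{ij}(s))$ has image $y_{ij}(\eta(s))$ for every word $s$. Therefore $\Theta$ takes each of the relators (R1)--(R3) into $[F,R]$.

An element of $[F,R]$ is a product of conjugates of relators and their inverses in which each relator has exponent sum zero. Define $f$ by $\Theta$ on the $1$--skeleton, and by such products on the $2$--cells.
\end{proof}

Call a homomorphism $h\colon\Gamma\to G$ \emph{rationally $2$--connected} if it induces an isomorphism on $H_1(\ ;\Q)$ and a surjection on $H_2(\ ;\Q)$. Call $\alpha\in\Gamma$ \emph{persistent} if $h(\alpha)\neq1$ whenever $h\colon\Gamma\to G$ is rationally $2$--connected and $G$ is finitely presented.

Let $\K=\Q[[t]]$. The following is a well-known form of Stallings' theorem \cite{St2}.

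\begin{lemma}\label{extend}
Let $h\colon\Gamma\to G$ be rationally $2$--connected, and let $B$ be a $t$--adically complete $\K$--algebra. For each homomorphism $\rho\colon\Gamma\to1+tB$ there is a unique homomorphism $\psi\colon G\to1+tB$ with $\psi h=\rho$.
\end{lemma}

\begin{proof}
The group $1+tB$ is the inverse limit of the groups $B_k=(1+tB)/(1+t^kB)$. Here $B_1$ is trivial, and $B_{k+1}\to B_k$ is a central extension by a $\Q$--vector space $A$. Suppose $\psi_k\colon G\to B_k$ has been found. The obstruction to lifting it lies in the kernel of $H^2(G;A)\to H^2(\Gamma;A)$, which is zero. Since $H^1(G;A)\to H^1(\Gamma;A)$ is bijective, exactly one lift is compatible with $\rho$.
\end{proof}

Finally, let $\Alg\subset\K$ be the ring of power series that are algebraic over $\Q(t)$. Like $\K$, it is a discrete valuation ring with uniformizer $t$ and residue field $\Q$.

\begin{lemma}\label{series}\mbox{}
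\begin{enumerate}
\item If a finite system of polynomial equations with coefficients in $\Q[t]$ has a solution in $\K$, then it has a solution in $\Alg$.
\item The series $\xi=\sum_{k\geq4}t^{2^k-1}$ does not lie in $\Alg$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is the one variable case of Artin approximation, due to Greenberg \cite{Gr}; see also Theorem 1.10 of \cite{Ar}. For (2), the coefficients of an algebraic series over $\Q$ satisfy a nontrivial linear recurrence with polynomial coefficients (Section 6.4 of \cite{Sta}). The leading polynomial has finitely many roots, so an algebraic series with arbitrarily long gaps is a polynomial.
\end{proof}

\section{Contractible manifolds: terminology and known facts}\label{background}

A manifold is \emph{open} if it is non-compact and has empty boundary. We work in the PL category, except that the embeddings we rule out, and their target manifolds, are only assumed to be topological.

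Let $M^n$ ($n\geq5$) be a contractible open manifold. It has one end. By a \emph{neighborhood of infinity} we mean a connected set $U=M^n-\inte K$, where $K$ is a compact codimension $0$ submanifold. By drilling out arcs we can arrange that $\partial U$ is connected, and we always do so. Choose such neighborhoods $U_0\supset U_1\supset\cdots$ with empty intersection, and base their fundamental groups along a proper ray. Then $M^n$ is \emph{semistable at infinity} if, for each $i$, the image of $\pi_1(U_j)\to\pi_1(U_i)$ is independent of $j$ for large $j$. It is \emph{simply connected at infinity} if these images are eventually trivial. See \cite{Gui} for more on these notions.

\begin{theorem}[From \cite{St1}]\label{stallings}
A contractible open PL $n$--manifold ($n\geq5$) that is simply connected at infinity is homeomorphic to $\R^n$.
\end{theorem}

Homologically there is no condition to check. Duality gives $H_1(M^n-K)\cong H^{n-2}(K)$, and each $K$ contracts in a larger compact submanifold. Hence $H_1(U_j)\to H_1(U_i)$ is zero for $j$ large.

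We will perform surgery on circles and $2$--spheres in stably parallelizable $n$--manifolds. Since $n\geq5$, a locally finite family of maps of such spheres can be approximated by disjoint embeddings. Their normal bundles are stably trivial of rank at least $3$, and so are trivial. Singular $2$--disks can be pushed off the spheres before surgery, and loops can be pushed off the belt spheres afterwards.

Lastly, $H_c^*$ denotes integral cohomology with compact supports. It is a proper homotopy invariant, and an oriented $(n+1)$--manifold $N$ satisfies $H_k(N,\partial N)\cong H_c^{n+1-k}(N)$.

\section{Compact subsets and the Main Theorem}\label{compact}

We begin with cases in which compact subsets do embed.

\begin{example}
The double of a compact contractible $n$--manifold ($n\geq5$) is a homotopy sphere, hence a sphere. So every compact subset of $M^n$ embeds in $\R^n$ if $M^n$ is exhausted by compact contractible submanifolds. This applies to the exotic covers of \cite{Da}, and to all contractible manifolds that are pseudo-collarable in the sense of \cite{Gui}.
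\end{example}

Theorem \ref{positive} needs no such exhaustion. Its proof is a version of the Kervaire--Quillen plus construction \cite{Ke}. We use perfectness to produce $2$--spheres dual to given codimension two spheres, as in Section 8 of \cite{Gui}.

\begin{lemma}\label{plus}
Let $M$ be a contractible open $n$--manifold ($n\geq5$) that is semistable at infinity, and let $K\subset M$ be compact. Then finitely many surgeries on circles and $2$--spheres, all performed outside $K$, yield a contractible manifold $M'$ containing a compact set $K'\supset K$ such that every loop in $M'-K'$ contracts in $M'-K$.
\end{lemma}

\begin{proof}
Let $U$ be a neighborhood of infinity that misses $K$. Choose a neighborhood of infinity $V\subset U$ such that all smaller ones have the same image $P$ in $\pi_1(U)$ as $V$ does. One of these smaller neighborhoods maps trivially to $H_1(V)$. Hence $P\subset[P,P]$, that is, $P$ is perfect.

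Since $M$ is simply connected, $\pi_1(V)$ is normally generated by the image of $\pi_1(\partial V)$. It is therefore normally generated by finitely many disjoint circles $\gamma_1,\dots,\gamma_m\subset\inte V$. These bound disjoint disks in $M$. Surgery on the circles, with the framings given by the disks, changes $M\supset U\supset V$ into $M^*\supset U^*\supset V^*$. Here $V^*$ is simply connected, and $M^*$ is the connected sum of $M$ with $m$ copies of $S^2\times S^{n-2}$. Intersection numbers with the $m$ belt spheres identify $H_2(M^*)$ with $\Z^m$.

A parallel copy of $\gamma_i$ bounds a disk in $V^*$ that meets the $i$th belt sphere once and misses the others. Because $P$ is perfect, it also bounds a singular oriented surface in $U$ whose fundamental group maps into $P$. We may assume that this surface misses the surgery regions. The disk and the surface together form a closed surface whose fundamental group maps trivially to $\pi_1(U^*)$. Applying the Hurewicz theorem in the universal cover of $U^*$, we see that this closed surface is homologous in $U^*$ to a $2$--sphere.

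Thus a basis of $H_2(M^*)$ is represented by disjoint framed $2$--spheres in $\inte U^*$. Surgery on them kills $H_2(M^*)$ along with the dual group $H_{n-2}(M^*)$, and gives a contractible manifold $M'$. Let $K'$ be a compact set containing $M-\inte V$ and all the surgery regions. A loop outside $K'$ contracts in $V^*$, and the contraction can be pushed off the $2$--spheres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $K_0$ be a compact subset of $M_0=M^n$. Lemma \ref{plus} does not change the end, so it can be applied repeatedly. We get contractible manifolds $M_i$ and compacta $K_i\subset M_i$ such that $M_{i+1}$ comes from $M_i$ by surgeries outside $K_i$, and loops in $M_{i+1}-K_{i+1}$ contract in $M_{i+1}-K_i$. At each step, enlarge $K_{i+1}$ so that its interior contains $K_i$, a contraction of $K_i$, and all surgery regions used so far. Arrange also that the sets $M_i-K_i\subset M^n$ have empty intersection.

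Then $M_\infty=\bigcup K_i$ is a contractible open manifold. It is obtained from $M_{i+1}$ by a locally finite sequence of surgeries on circles and $2$--spheres outside $K_{i+1}$. A loop in $M_\infty-K_{i+1}$ can be pushed out of these surgery regions. It then bounds a singular disk in $M_{i+1}-K_i$, which can be pushed off the surgered spheres. So the loop contracts in $M_\infty-K_i$. By Theorem \ref{stallings}, $M_\infty$ is homeomorphic to $\R^n$, and it contains $K_0$.
\end{proof}

We turn now to the obstruction.

\begin{proposition}\label{obstruction}
Let $X$ be a finite connected complex and let $\alpha\in\pi_1(X)$ be persistent. Let $C_0$ be a compact codimension $0$ submanifold of a contractible open manifold $M^n$ ($n\geq5$). Suppose there is a map $j\colon X\to M^n-C_0$ such that
\begin{enumerate}
\item $j$ induces isomorphisms on $H_1$ and $H_2$, and
\item $j_*(\alpha)=1$.
\end{enumerate}
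Then some compact codimension $0$ submanifold $C\subset M^n$ embeds in no closed $n$--manifold with the rational homology of $S^n$.
\end{proposition}

\begin{proof}
Extend $j$ to a map of the cone $cX$ into $M^n$. Choose $C$ so that its interior $O$ contains $C_0$, the image of $cX$, and a null-homotopy of $j_*(\alpha)$ in $M^n-C_0$.

Suppose $C$ embeds in a rational homology $n$--sphere $\Sigma$. By invariance of domain we may regard $O$ as an open subset of $\Sigma$. Let $Z$ be either $M^n$ or $\Sigma$, let $k=1$ or $2$, and use rational coefficients. The map $H_k(X)\to H_k(Z-C_0)$ induced by $j$ is the composition
\[
H_k(X)\cong H_{k+1}(cX,X)\longrightarrow H_{k+1}(O,O-C_0)\cong H_{k+1}(Z,Z-C_0)\cong H_k(Z-C_0).
\]
The one arrow here does not depend on $Z$. Taking $Z=M^n$ shows that it is an isomorphism. Hence $X\to\Sigma-C_0$ induces isomorphisms on $H_1(\ ;\Q)$ and $H_2(\ ;\Q)$.

Let $G$ be the fundamental group of the component of $\Sigma-C_0$ containing $j(X)$. This component is the interior of a compact manifold, so $G$ is finitely presented. The second homology of a connected space surjects onto that of its fundamental group, so $\pi_1(X)\to G$ is rationally $2$--connected. It kills $\alpha$, by the choice of $C$. This contradicts persistence.
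\end{proof}

The Main Theorem follows at once from Proposition \ref{obstruction} and the next statement.

\begin{theorem}\label{existence}
There are a finite connected $2$--complex $X$ and a persistent element $\alpha\in\pi_1(X)$ such that, for every $n\geq5$, some $M^n$, $C_0$ and $j$ satisfy the hypotheses of Proposition \ref{obstruction}.
\end{theorem}

\section{Proof of the Main Theorem: the plan}\label{outline}

We will obtain $M^n$ as the boundary of an $(n+1)$--dimensional thickening of a locally finite $3$--complex $T\cup cX$, where $T\cap cX=X$. The part of the boundary lying over the cone will be $C_0$, and its complement will resemble $T$ in low dimensions. Thus we want $X\hookrightarrow T$ to be a homology equivalence that kills $\alpha$. For the boundary to be contractible we also want $H_c^*(T\cup cX)=0$.

There are three steps. In Section \ref{complex} we find $X$ and $\alpha$, together with a homologically trivial map $f\colon X\to X$ such that $\alpha$ is a commutator expression in $f_*(\alpha)$. In Section \ref{persistent} we prove that $\alpha$ is persistent. The idea is that a finite reason for the death of $\alpha$ would make the series $\xi$ algebraic. In Section \ref{manifold} we build $T$ from the mapping telescope of $f$, by killing one copy of $\alpha$ at each level, and then thicken it.

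\section{Obtaining the $2$--complex}\label{complex}

Let $S$ be the semigroup with letters $a,b,e,p,q,u$, with relations $uc=cu$ for each letter $c\neq u$, and with the further relations
\[
qa=ua^2q,\qquad pa=ap,\qquad qe=pe,\qquad bp=bq.
\]
One may picture a tape of $a$'s that begins at $b$ and ends at $e$. A head $q$ moves right and doubles the tape, and then returns as $p$. Put
\[
w=bqa^4e.
\]
Let $\theta$ be the substitution with $\theta(a)=a^2$, and $\theta(c)=uc$ for every other letter $c$. In particular $\theta(u)=u^2$.

\begin{lemma}\label{machine}
The substitution $\theta^2$ satisfies the hypotheses of Lemma \ref{selfmap}, and $w=u^3\theta^2(w)$ in $S$.
\end{lemma}

\begin{proof}
Proper moves take both $\theta(qa)=uqa^2$ and $\theta(ua^2q)=u^2a^4uq$ to $u^3a^4q$. Every other relation has two sides of length $2$. Their images under $\theta$ have length $4$, and are related by moves on subwords of length $2$. So $\theta$ takes any move to a sequence of proper moves, and the same is then true of $\theta^2$. Also, $\theta^2$ takes each letter to a word of length $4$.

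In $S$ we have
\[
w=u^4ba^8qe=u^4ba^8pe=u^4bpa^8e=u^4bqa^8e=u\,\theta(w).
\]
Applying $\theta$ gives $\theta(w)=u^2\theta^2(w)$, and the last assertion follows.
\end{proof}

From now on, $\Gamma=\Gamma(S)$, $X$ is its presentation $2$--complex, and $\alpha=x_{12}(w)$.

\begin{corollary}\label{shift}
There is a cellular map $f\colon X\to X$ that is zero on reduced homology and cohomology, and there are $g,g'\in\Gamma$, such that
\[
\alpha=[g,[g',f_*(\alpha)]].
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{selfmap} with $\eta=\theta^2$, and take $g=x_{13}(u)$ and $g'=x_{31}(u^2)$. By Lemma \ref{steinberg}, the double commutator equals $x_{12}(u^3\theta^2(w))=\alpha$.
\end{proof}

\section{Obtaining persistence}\label{persistent}

Corollary \ref{shift} implies that $\alpha$ dies in every nilpotent quotient of $\Gamma$, so Lemma \ref{extend} cannot detect it directly. We will instead use operators that satisfy all but one of the relations of $S$, and fail the remaining one by an error of finite rank.

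Let $\Pi=\Q[z][[t]]$. Put $z_0=1$ and $z_{k+1}=t^2z_k^2$, so that $z_k=t^{2^{k+1}-2}$. Define $\K$--linear maps $\sigma\colon\Pi\to\Pi$ and $\varphi\colon\Pi\to\K$ by
\[
(\sigma v)(z)=v(t^2z^2),\qquad \varphi(v)=\sum_{k\geq0}\bigl(v(z_k)-v(0)\bigr).
\]
The $k$th term of the sum is divisible by $z_k$, so the sum converges. It telescopes to give
\begin{equation}\label{telescope}
\varphi(v)-\varphi(\sigma v)=v(1)-v(0).
\end{equation}
The device of using a functional equation whose formal solutions are not of the expected kind goes back to Becker's counterexample to Artin approximation over subrings \cite{Be}.

Let $\Lambda=\Lambda_0\oplus\Lambda_1\oplus\Lambda_2\oplus\Lambda_3$, where $\Lambda_0=\Lambda_3=\K$ and $\Lambda_1=\Lambda_2=\Pi$. To each letter $c$ we assign a $\K$--linear operator $\hat c$ on $\Lambda$, which is zero on the summands not mentioned:
\begin{align*}
\hat u&=\text{multiplication by }t\text{ on }\Lambda,
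&\hat a&=\text{multiplication by }tz\text{ on }\Lambda_1\oplus\Lambda_2,\\
\hat e&\colon\Lambda_3\to\Lambda_2,\quad v\mapsto tv,
&\hat p&\colon\Lambda_2\to\Lambda_1,\quad v\mapsto tv,\\
\hat q&\colon\Lambda_2\to\Lambda_1,\quad v\mapsto t\,\sigma v,
&\hat b&\colon\Lambda_1\to\Lambda_0,\quad v\mapsto t\,\varphi(v).
\end{align*}
For a word $s$, let $\hat s$ be the corresponding product. Both $\hat q\hat a$ and $\hat u\hat a^2\hat q$ send $v\in\Lambda_2$ to $t^4z^2\sigma v\in\Lambda_1$. Also $\hat p\hat a=\hat a\hat p$ and $\hat q\hat e=\hat p\hat e$, and $\hat u$ is central. The last relation fails: by \eqref{telescope},
\begin{equation}\label{error}
\hat b\hat p-\hat b\hat q\colon\Lambda_2\to\Lambda_0,\qquad v\mapsto t^2\bigl(v(1)-v(0)\bigr).
\end{equation}
Finally, $\hat q\hat a^4\hat e$ sends $1\in\Lambda_3$ to $t^{14}z^8$. Therefore
\begin{equation}\label{value}
\hat w\colon\Lambda_3\to\Lambda_0\quad\text{is multiplication by}\quad t^{15}\sum_{k\geq0}z_k^8=\xi.
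\end{equation}

Let $\Lambda_2'=\{v\in\Lambda_2: v(0)=v(1)=0\}$, and consider the flag of direct summands
\[
L_0=\Lambda_0^5\ \subset\ L_1=(\Lambda_0\oplus\Lambda_1\oplus\Lambda_2')^5\ \subset\ L=\Lambda^5 .
\]
We have $L_0=\K^5$. We identify $L/L_1$ with $\K^{15}$, using the coordinates $v(0)$ and $v(1)$ on each copy of $\Lambda_2$ and the given coordinate on each copy of $\Lambda_3$.

Let $B$ be the ring of $\K$--linear endomorphisms of $L$ that preserve the flag. After choosing complements, its elements are $3\times3$ block upper triangular matrices. The upper right corner is the ideal
\[
J=\operatorname{Hom}_\K(L/L_1,L_0)=\Mat_{5\times15}(\K),
\]
and $J^2=0$. Since $L$ is torsion-free and $t$--adically complete, both $B$ and $B/J$ are $t$--adically complete. The first and last diagonal blocks give a ring homomorphism
\[
\lambda\colon B/J\to\Mat_5(\K)\times\Mat_{15}(\K).
\]
The conjugation action of $1+tB$ on $J$ depends only on these two blocks. Let $J_\Alg\subset J$ consist of the matrices with entries in $\Alg$.

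Write $E_{ij}$ for the $5\times5$ matrix units. Each $E_{ij}\hat c$ lies in $tB$, so we may define
\[
\rho\colon F\to1+tB,\qquad\rho(x_{ij}(c))=1+E_{ij}\hat c.
\]
The usual identities for elementary matrices give $\rho(x_{ij}(s))=1+E_{ij}\hat s$ for all words $s$, and show that $\rho$ kills the relators (R1) and (R2). Together with \eqref{error} and \eqref{value}, this yields the first two of the following facts. The third is clear from the definitions of the operators.
\begin{itemize}
\item[(a)] $\rho$ takes every defining relator of $\Gamma$ into $1+J_\Alg$. In particular, it induces $\bar\rho\colon\Gamma\to1+t(B/J)$.
\item[(b)] $\rho(x_{12}(w))-1$ lies in $J$, and has $\xi$ as an entry.
\item[(c)] The matrices $\lambda\bar\rho(x_{ij}(c))^{\pm1}$ have entries in $\Q[t]$.
\end{itemize}

\begin{proposition}\label{alpha}
The element $\alpha\in\Gamma$ is persistent.
\end{proposition}

\begin{proof}
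Let $h\colon\Gamma\to G$ be rationally $2$--connected, with $G$ finitely presented, and suppose $h(\alpha)=1$. Choose a finite presentation $G=F'/R'$ that contains the generators and relators of $\Gamma$, in such a way that the inclusion induces $h$. By Lemma \ref{extend} there is a homomorphism $\psi\colon G\to1+t(B/J)$ with $\psi h=\bar\rho$. It makes $J$ a $G$--module, and $G$ acts trivially on $J/tJ$.

\begin{claim}
$J_\Alg$ is a $G$--submodule of $J$.
\end{claim}

Consider homomorphisms from $G$ to $1+t(\Mat_5(\K)\times\Mat_{15}(\K))$ whose composition with $h$ is $\lambda\bar\rho$. Write the images of the new generators, and of their inverses, in the form $1+tZ$, and treat the entries of the matrices $Z$ as unknowns. By (c), these homomorphisms correspond to the solutions in $\K$ of a finite system of polynomial equations over $\Q[t]$. By Lemma \ref{extend}, $\lambda\psi$ is the only solution. By Lemma \ref{series}(1), it must have entries in $\Alg$. This proves the claim.

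\begin{claim}
There is a finite $3$--complex $Y\supset X$, whose $2$--skeleton is the presentation complex of $G$, such that $H^*(Y,X;J_\Alg)=0$ and $H^*(Y,X;J)=0$.
\end{claim}

Let $Y^{(2)}$ be the presentation complex. Since $h$ is an isomorphism on $H_1(\ ;\Q)$, we have $H_1(Y^{(2)},X;\Q)=0$, and $H_2(Y^{(2)},X;\Q)$ is the cokernel of $H_2(X;\Q)\to H_2(Y^{(2)};\Q)$. Since $h$ is onto on $H_2(\ ;\Q)$, Hopf's theorem shows that this cokernel is spanned by spherical classes. Attach $3$--cells along spheres representing a basis. The result is a finite complex $Y$ with $H_*(Y,X;\Q)=0$.

Now $C^*(Y,X;J_\Alg)$ is a finite complex of finitely generated free $\Alg$--modules. Its reduction modulo $t$ has constant rational coefficients, and so is acyclic. By Nakayama's lemma the complex itself is acyclic. The same argument works for $J$, and the claim is proved.

\medskip

Extend $\rho$ to $F'$ by lifting to $1+tB$ the values of $\psi$ on the new generators. Then $\rho(R')\subset1+J$. Because $J^2=0$, the rule $r\mapsto\rho(r)-1$ defines a $G$--homomorphism $R'/[R',R']\to J$. Its domain is the group of cellular $1$--cycles of the universal cover $\widetilde Y$. Composing with the boundary map, we obtain an equivariant cochain
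\[
\omega\colon C_2(\widetilde Y)\to J,
\]
which is a cocycle since it factors through $\partial$.

By (a), the restriction of $\omega$ to the cells over $X$ takes values in $J_\Alg$. Since $H^3(Y,X;J_\Alg)=0$, this restriction extends to a cocycle $\omega'$ on $Y$ with values in $J_\Alg$. Since $H^2(Y,X;J)=0$, we have $\omega-\omega'=\delta\beta$ for a $1$--cochain $\beta$ that vanishes on all edges over $X$.

As $h(\alpha)=1$, the loop $x_{12}(w)$ lifts to a loop in $\widetilde Y$. The lift consists of edges over $X$, and it bounds a $2$--chain $\Delta$. Hence
\[
\rho(x_{12}(w))-1=\omega(\Delta)=\omega'(\Delta)+\beta(\partial\Delta)=\omega'(\Delta)\in J_\Alg .
\]
By (b), $\xi\in\Alg$. This contradicts Lemma \ref{series}(2).
\end{proof}

\section{Obtaining the manifold}\label{manifold}

We first kill $\alpha$ in a locally finite complex. Apart from the control at infinity, this is the usual way of killing a relatively perfect subgroup (see \cite{Bo}).

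\begin{lemma}\label{T}
There is a locally finite $3$--complex $T\supset X$ such that
\begin{enumerate}
\item $H_*(T,X)=0$ and $\alpha$ is trivial in $\pi_1(T)$, and
\item $T\cup cX$ is contractible and $H_c^*(T\cup cX)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=X_0,X_1,X_2,\dots$ be copies of $X$. Let $Z_i$ be the mapping cylinder of the map $f\colon X_{i+1}\to X_i$ from Corollary \ref{shift}, and put $Z=\bigcup_{i\geq0}Z_i$. This complex is locally finite, and each tail $Z_{\geq i}=\bigcup_{k\geq i}Z_k$ deformation retracts to $X_i$. So $Z\cup cX$ is contractible, and
\[
H_c^k(Z\cup cX)=\varinjlim H^k(Z\cup cX,Z_{\geq i})\cong\varinjlim\widetilde H^{k-1}(X_i)=0,
\]
because the bonding maps $f^*$ are zero.

Let $\alpha_i$ be the copy of $\alpha$ in $X_i$, and attach a $2$--cell $d_i$ along it. In $\pi_1(Z_i)$ we have $\alpha_i=[g,[g',\alpha_{i+1}]]$. Hence $\alpha_i$ also bounds a singular disk in $Z_i\cup d_{i+1}$ that passes over $d_{i+1}$ algebraically zero times. This disk and $d_i$ together give a map $S^2\to Z_i\cup d_i\cup d_{i+1}$. Attach a $3$--cell along this map for each $i$, and call the result $T$.

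The complex $T$ is locally finite, and $\alpha$ dies in it. Modulo $Z$, the boundary of the $i$th $3$--cell is $\pm d_i$. So the cellular chain complex of $(T,Z)$ is a direct sum of isomorphisms $\Z\to\Z$, and the same is true of its complex of finitely supported cochains. This gives $H_*(T,X)=0$ and $H_c^*(T\cup cX)=0$. Finally, $\pi_1(X)\to\pi_1(T)$ is onto, so the acyclic complex $T\cup cX$ is simply connected.
\end{proof}

By using simplicial approximations and simplicial mapping cylinders in this construction, we may take $T$ to be a $3$--dimensional simplicial complex, with $X$ a full subcomplex.

\begin{proof}[Proof of Theorem \ref{existence}]
By Proposition \ref{alpha}, $\alpha$ is persistent. Fix $n\geq5$. By general position, embed the $2$--skeleton $T^{(2)}$ as a closed subpolyhedron of the upper half-space $\R^{n+1}_+$, meeting $\R^n$ exactly in $X$. Let $Q$ be a regular neighborhood of $T^{(2)}$ that meets $\R^n$ in a regular neighborhood $\nu$ of $X$. Put $\partial_+Q=\partial Q-\inte\nu$. Then $Q-T^{(2)}$ deformation retracts to $\partial_+Q$, so $(Q,\partial_+Q)$ is $(n-2)$--connected by general position.

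Push the boundary of each $3$--simplex of $T$ off $T^{(2)}$ and out into the interior of $\partial_+Q$. This can be done by a locally finite family of homotopies. Since $\partial Q$ is a stably parallelizable $n$--manifold, we may take the results to be disjoint framed $2$--spheres. Attach a $3$--handle to $Q$ along each of them, and call the result $N$. The pair $(N,\nu)$ is proper homotopy equivalent to $(T,X)$.

Put $E=\partial N-\inte\nu$. The trace of the surgeries from $\partial_+Q$ to $E$ is built on $E$ with handles of index $n-2\geq3$. Up to homotopy, $N$ is the union of this trace and $Q$ along $\partial_+Q$. Therefore
\begin{equation}\label{twoconn}
(N,E)\text{ is $2$--connected.}
\end{equation}

Let $D$ be an $(n+1)$--cube in the lower half-space whose top face contains $\nu$ in its interior. Define
\[
\widehat N=N\cup_\nu D,\qquad C_0=\partial D-\inte\nu,\qquad M^n=\partial\widehat N=C_0\cup E .
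\]

\begin{claim}
$M^n$ is a contractible open manifold.
\end{claim}

The manifold $\widehat N$ is proper homotopy equivalent to $T\cup cX$. By Lemma \ref{T} it is contractible, and
\[
H_k(\widehat N,M^n)\cong H_c^{n+1-k}(\widehat N)=0\quad\text{for all }k.
\]
So $M^n$ is acyclic. In particular it is non-compact, and it has no boundary. By \eqref{twoconn}, the pair $(M^n\cup N,M^n)$ is $2$--connected. Moreover, $\widehat N$ is obtained from $M^n\cup N=\partial D\cup N$ by attaching one $(n+1)$--cell. Hence $\pi_1(M^n)\cong\pi_1(\widehat N)=1$, and the claim follows.

\begin{claim}
$H_k(E)\to H_k(N)$ is an isomorphism for $k=1,2$.
\end{claim}

Since $M^n$ and $\widehat N$ are acyclic, this map may be identified with $H_{k+1}(M^n,E)\to H_{k+1}(\widehat N,N)$. By excision the latter is $H_{k+1}(\partial D,\nu)\to H_{k+1}(D,\nu)$, which is an isomorphism because $k+1<n$.

\medskip

Since $X$ is $2$--dimensional, \eqref{twoconn} shows that the inclusion $X\hookrightarrow N$ is homotopic to a map $j$ into $\inte E=M^n-C_0$. By Lemma \ref{T}(1) and the last claim, $j$ induces isomorphisms on $H_1$ and $H_2$. By \eqref{twoconn} we have $\pi_1(E)\cong\pi_1(N)\cong\pi_1(T)$, so $j_*(\alpha)=1$. This proves Theorem \ref{existence}, and with it the Main Theorem.
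\end{proof}

\begin{remark}
The double of a compact rationally acyclic $n$--manifold is a rational homology sphere, so the set $C$ in the Main Theorem embeds in no such manifold. In particular it embeds in no compact contractible $n$--manifold. By Theorem \ref{positive}, no contractible open PL $n$--manifold containing $C$ is semistable at infinity. On the other hand, $C\times[0,1]$ embeds in $M^n\times\R\approx\R^{n+1}$.
\end{remark}

\section{Questions}\label{questions}

Theorem \ref{mcmillan} and the Main Theorem leave one dimension undecided. Does every compact subset of a contractible open $4$--manifold embed topologically in $\R^4$? The proof of Proposition \ref{obstruction} is valid for $n=4$. The difficulty lies in Section \ref{manifold}, where we needed disjoint embedded $2$--spheres.

Our set $C$ has codimension $0$, while compact subpolyhedra of codimension at least three always embed, by engulfing. Can a finite $(n-2)$--complex embed piecewise linearly in a contractible $n$--manifold ($n\geq5$), but not in $\R^n$?

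Finally, can the manifold in the Main Theorem be chosen to cover a closed manifold? By Theorem \ref{positive}, the covering group would be a finitely presented group that is not semistable at infinity, and no such group is known.

\end{document}
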